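# Reducibility of quasi-periodically forced Klein–Gordon and Schrödinger equations on every flat torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bambusi, Langella and Montalto proved reducibility for a transport equation, as a first multidimensional model with unbounded perturbations and dense eigenvalue differences. We prove reducibility for the Klein–Gordon equation on every flat torus, in every dimension, with a small quasi-periodic perturbation of any order less than two. We also prove it for the Schrödinger equation with a small quasi-periodic potential on every flat torus, for almost every frequency in a given Diophantine class. In both cases all Sobolev norms stay bounded and all solutions are almost periodic.

## 1. Introduction

### 1.1 Previous results

The following account is from memory; I could not search the literature.

* **Transport.** The source paper [BLM] and Feola–Giuliani–Montalto–Procesi treat linear dispersion, where the difference of the unperturbed eigenvalues at $j,j'$ depends only on $j-j'$. Later multidimensional applications to fluids (Baldi–Montalto, Franzoi–Montalto, Feola–Montalto–Terracina) use this structure or conservation of momentum.
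* **Schrödinger.** Eliasson–Kuksin (2009) proved reducibility for analytic potentials on the square torus, where the eigenvalues are integers. Grébert–Paturel and Feola–Grébert–Nguyen treat other spectra made of separated clusters. On general flat tori, the known results are growth bounds $O(|t|^\delta)$ for Sobolev norms (Berti–Maspero and Bambusi–Langella–Montalto, after Bourgain and Delort).
* **Klein–Gordon.** Reducibility is known in dimension one (Chierchia–You; Berti–Feola–Procesi–Terracina for maximal order) and on spheres (Grébert–Paturel). On $\mathbb T^d$, Montalto treated perturbations $a(\omega t)\Delta$ plus finite rank. Bourgain and Berti–Bolle constructed quasi-periodic nonlinear waves by methods that do not give reducibility. Eliasson announced *almost* reducibility for potentials.

To my knowledge, reducibility was open for Klein–Gordon on the square torus $\mathbb T^2$, and for Schrödinger on irrational tori, even for multiplicative analytic potentials.

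### 1.2 New results

Fix $d,n\ge1$ and any flat torus $\mathbb R^d/\Gamma$. Its Fourier modes are $e^{ij\cdot x}$, with $j$ in a lattice $\mathsf L$. Let $\varphi\in\mathbb T^n$ and $\omega\in\Omega=[1,2]^n$. We use the Euclidean norm for $d$-vectors and the maximum norm for $n$-tuples.

A *perturbation of order $t$* is a family of $L^2$-symmetric pseudodifferential operators whose symbol satisfies
$$|\partial_\xi^\alpha\partial_{\varphi,x}^{\alpha'}\partial_\omega^{\alpha''}v(\varphi,x,\xi;\omega)|\le C_{\alpha\alpha'}\langle\xi\rangle^{t-|\alpha|}\qquad(|\alpha''|\le2).$$
A smooth real potential has order $0$. We allow dependence on $\omega$, as it occurs in linearizations of nonlinear equations. For $\mathsf m>0$, consider
$$u_{tt}-\Delta u+\mathsf m u+\varepsilon W(\omega t)u=0,\qquad W\text{ of order}<2,\tag{KG}$$
$$iu_t=\big(\sqrt{-\Delta+\mathsf m}+\varepsilon V(\omega t)\big)u,\qquad V\text{ of order}<1,\tag{HW}$$
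$$iu_t=(-\Delta+\varepsilon V(\omega t))u,\qquad V\text{ of order }0.\tag{S}$$
All three have the form
$$i\dot z=H(\omega t)z,\qquad H=J(\Lambda+\varepsilon V).$$
For (HW) and (S), $J=1$ and $\Lambda$ is the unperturbed operator. For (KG), take $\Lambda=\sqrt{-\Delta+\mathsf m}$ and $z_\pm=2^{-1/2}(\Lambda^{1/2}u\pm i\Lambda^{-1/2}u_t)$. Then
$$J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad V=\tfrac12\Lambda^{-1/2}W\Lambda^{-1/2}\begin{pmatrix}1&1\\1&1\end{pmatrix},$$
and $V$ has order less than $1$.

Index the orthonormal Fourier basis $e_a$ by $a=j$ or $a=(j,\pm)$. Write $Je_a=\sigma_ae_a$, $\Lambda e_a=\lambda_ae_a$ and $w_a=\langle j\rangle$. Let $\mathcal H^s$ be the Sobolev spaces. The operator norm $\|\cdot\|_{s\to s'}$ includes a supremum over real $\varphi$, and $\|\cdot\|=\|\cdot\|_{0\to0}$.

Put $X^\sharp=JX^*J$ and $D=-i\partial_\varphi$, so that $H^\sharp=H$. The substitution $z=\Psi(\omega t)v$ replaces $H$ by
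$$H^\Psi=\Psi^{-1}(H\Psi+\omega\cdot D\Psi).$$

**Definition.** A family $\Psi(\varphi)$ is *$\rho$-admissible* if $\Psi^\sharp=\Psi^{-1}$, the maps $\Psi^{\pm1}$ are strongly smooth on $\mathcal H^\infty$, and
$$\|\partial_\varphi^\alpha\Psi^{\pm1}\|_{s+\rho|\alpha|\to s}<\infty\qquad\text{for all }s\in\mathbb R,\ \alpha\in\mathbb N^n.$$
The equation is *$\rho$-reducible* if, for some $\rho$-admissible $\mathcal U$,
$$H^{\mathcal U}=\operatorname{diag}(\mu_a),\qquad \mu_a=\sigma_a\lambda_a+O(w_a^\rho)\ \text{ real constants}.$$

Admissible families form a group. They are symplectic and bounded on every $\mathcal H^s$ without loss.

**Theorem A.** For (KG) and (HW), with any $\mathsf m>0$, there are $\rho\in(0,1)$ and Borel sets $\Omega_\varepsilon\subset\Omega$, with $|\Omega\setminus\Omega_\varepsilon|\to0$ as $\varepsilon\to0$, such that the equation is $\rho$-reducible for all $\omega\in\Omega_\varepsilon$. If $W$ preserves real functions, $\mathcal U$ can be chosen to preserve the real subspace $z_-=\overline{z_+}$.

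**Theorem B.** Fix $\gamma,\tau>0$ and $\rho\in(0,1)$. There is $\varepsilon_0>0$ such that, for each $|\varepsilon|\le\varepsilon_0$, equation (S) is $\rho$-reducible for almost every $\omega\in\Omega$ satisfying
$$|\omega\cdot l|\ge\gamma|l|^{-\tau}\qquad(l\in\mathbb Z^n\setminus\{0\}).\tag{1}$$

**Corollary.** For these frequencies and every $s$, each $\mathcal H^s$ solution is almost periodic in $\mathcal H^s$, and
$$C_s^{-1}\|z(0)\|_{\mathcal H^s}\le\|z(t)\|_{\mathcal H^s}\le C_s\|z(0)\|_{\mathcal H^s}\qquad(t\in\mathbb R).$$

Indeed, $z(t)=\sum_av_ae^{-i\mu_at}\mathcal U(\omega t)e_a$, with convergence uniform in $t$. We do not assert that $\mathcal U$ is close to the identity in operator norm.

### 1.3 Method and credits

Dense eigenvalue differences produce resonances at arbitrarily high spatial frequency. We absorb them by multiplying modes by phases $e^{im\cdot\varphi}$. These choices are discontinuous in $\omega$, and repeating them would ordinarily give only almost reducibility. Two ingredients overcome this:

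1. A measure estimate that needs no regularity of the conjugations in $\omega$ (Lemma 1).
2. A choice of phases under which each mode is rotated only finitely often (Proposition 4).

Several ideas are borrowed. Regularizing before a KAM iteration follows Baldi–Berti–Montalto and [BLM]. Rotating away resonances is due to Moser–Pöschel and Eliasson, and full-measure reducibility in finite dimension to Eliasson and Krikorian. Lemma 2 is a version of a lemma of Hou–You. Lemma 5 adapts arguments of Nekhoroshev and Bourgain. Condition (11) is related to the quadratic conditions of Bourgain and Berti–Bolle. Resonant pseudodifferential normal forms appear in work of Parnovski–Sobolev and Bambusi–Langella–Montalto.

## 2. Three lemmas

### 2.1 The measure estimate

For $X(\varphi)=\sum_l\hat X(l)e^{il\cdot\varphi}$, with normalized measure on $\mathbb T^n$, put
$$\|X\|_{\mathrm{HS},s}^2=\sum_{l,a,b}(|l|+w_a+w_b)^{2s}|\hat X_{ab}(l)|^2,$$
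$$\mathfrak b(X,Y)=\int\operatorname{tr}(XY^\sharp)\,d\varphi,\qquad T_\omega X=\omega\cdot DX+[H,X].$$
Then $|\mathfrak b(X,Y)|\le\|X\|_{\mathrm{HS},0}\|Y\|_{\mathrm{HS},0}$. The operator $T_\omega$ and its first two $\omega$-derivatives are bounded from $\|\cdot\|_{\mathrm{HS},2}$ to $\|\cdot\|_{\mathrm{HS},0}$, uniformly for $|\varepsilon|\le1$. Since $H^\sharp=H$,
$$\mathfrak b(T_\omega X,Y)=\mathfrak b(X,T_\omega Y).$$

Set $\ell=n+2d+1$, $s_0=\ell+2$ and $p=3\ell+3$. Let $\mathcal B(Q)$ be the set of $\omega\in\Omega$ for which some $X$ satisfies
$$\|X\|_{\mathrm{HS},s_0}\le Q,\qquad\|T_\omega X\|_{\mathrm{HS},0}\le Q^{-p},\qquad|\mathfrak b((\nabla_\omega T_\omega)X,X)|\ge1.$$

**Lemma 1.** The set $\mathcal B(Q)$ is closed, and $|\mathcal B(Q)|\le C/Q$ uniformly for $|\varepsilon|\le1$.

*Proof.* We may assume that $Q$ is large. Write $\mathcal B(Q)=\bigcup_{i=1}^n\mathcal B_i$ according to the component realizing the last inequality. Each $\mathcal B_i$ is closed, since closed $\|\cdot\|_{\mathrm{HS},s_0}$-balls are compact for $\|\cdot\|_{\mathrm{HS},2}$.

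Let $\Pi$ truncate to $|l|+w_a+w_b\le Q$. Its rank is $K\le CQ^{\ell-1}$. Take a segment in $\Omega$ parallel to the $i$-th axis, of length at most $h=Q^{-\ell-2}$, with parameter $t=\omega_i$. Suppose it contains $K+1$ points of $\mathcal B_i$ at mutual distance at least $h'=Q^{-2\ell-2}$, with witnesses $X_t$.

For two distinct such points, symmetry gives
$$|\mathfrak b((T_t-T_{t'})X_t,X_{t'})|=|\mathfrak b(T_tX_t,X_{t'})-\mathfrak b(X_t,T_{t'}X_{t'})|\le2Q^{1-p}.$$
By Taylor's formula,
$$|\mathfrak b(T'_tX_t,X_{t'})|\le2Q^{1-p}/h'+ChQ^2\le CQ^{-\ell}.$$
For all $t,t'$, replacing $X_{t'}$ by $\Pi X_{t'}$ changes this pairing by at most $CQ^{2-s_0}=CQ^{-\ell}$.

Thus the matrix $\big(\mathfrak b(T'_tX_t,\Pi X_{t'})\big)_{t,t'}$ is strictly diagonally dominant, hence invertible. This is impossible, because the $K+1$ vectors $\Pi X_{t'}$ are linearly dependent.

So $\mathcal B_i$ meets the segment in measure at most $2Kh'\le Ch/Q$. Sum over segments and apply Fubini's theorem. ∎

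We use the lemma through the following computation. For admissible $\Psi$, define
$$F_\Psi=\Psi^{-1}\big(D\Psi+(\nabla_\omega H)\Psi\big),\qquad c_\Psi(f)=\int\langle F_\Psi f,f\rangle\,d\varphi.$$
No $\omega$-derivative of $\Psi$ occurs. We have $F_\Psi^\sharp=F_\Psi$ and
$$F_{\Phi U}=U^{-1}F_\Phi U+U^{-1}DU.\tag{2}$$
Let $f,f'$ be finitely supported unit eigenvectors of $J$. Put $E=\langle\cdot,f'\rangle f$ and $X=e^{il\cdot\varphi}\Psi E\Psi^{-1}$. Then
$$T_\omega X=e^{il\cdot\varphi}\Psi\big((\omega\cdot l)E+[H^\Psi,E]\big)\Psi^{-1}.\tag{3}$$
Similarly, $(\nabla_\omega T_\omega)X=e^{il\cdot\varphi}\Psi(lE+[F_\Psi,E])\Psi^{-1}$. Since $E^\sharp=\pm E^*$,
$$\mathfrak b((\nabla_\omega T_\omega)X,X)=\pm\big(l+c_\Psi(f)-c_\Psi(f')\big).\tag{4}$$

### 2.2 Removing nonresonant terms

Let $A=\operatorname{diag}(\mu_a)$ be real, in an orthonormal eigenbasis of $J$, and put
$$\Xi_{ab}(l)=\omega\cdot l+\mu_a-\mu_b.$$
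Let $\pi$ multiply entries by a real cutoff that vanishes near $\Xi=0$ and is invariant under $(a,b,l)\mapsto(b,a,-l)$. Put $\mathcal S=\pi/\Xi$.

If $Y^\sharp=Y$ and $X=-\mathcal SY$, then $X^\sharp=-X$ and $\omega\cdot DX+[A,X]=-\pi Y$. Multiplication of entries by $\Xi$ is a derivation, so
$$(A+P)^{e^X}=A+e^{-X}Pe^X-\int_0^1e^{-tX}(\pi Y)e^{tX}dt=A-\pi Y+P+\mathcal R(Y).\tag{5}$$
Here, with $\operatorname{ad}_XG=[G,X]$,
$$\mathcal R(Y)=\sum_{i\ge1}\operatorname{ad}_X^i\Big(\frac P{i!}-\frac{\pi Y}{(i+1)!}\Big).\tag{6}$$

Let $|\cdot|_*$ be either of the norms
$$\text{(i)}\ \sum_le^{r|l|}\|\hat Y(l)\|_{\mathrm{HS}},\qquad\text{(ii)}\ \sum_{l,k}\big(1+\vartheta(|l|+|k|)\big)^s\sup_{j-j'=k}|\hat Y_{jj'}(l)|,$$
where $r,\vartheta,s\ge0$. Both are complete, submultiplicative, and monotone in the moduli of the entries.

**Lemma 2.** There is an absolute $c_0>0$ with the following property. If $P^\sharp=P$ and $|P|_*\le c_0\eta$, there is $X=-X^\sharp$ such that
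$$(A+P)^{e^X}=A+P',\qquad|X|_*\le2|P|_*/\eta,\qquad|P'|_*\le2|P|_*,$$
and $P'$ is supported on $|\Xi|<\eta$.

*Proof.* Take $\pi=\mathbf 1_{|\Xi|\ge\eta}$. On the ball $\{Y=Y^\sharp:|Y|_*\le2|P|_*\}$, the map $\mathcal R$ preserves $\sharp$-symmetry, has size at most $C|P|_*^2/\eta$, and has Lipschitz constant at most $C|P|_*/\eta$. So iteration from $Y=0$ converges to a solution of $Y=P+\mathcal R(Y)$. By (5), $P'=(1-\pi)Y$. ∎

### 2.3 Constant operators

**Lemma 3.** Let $0<\rho<1$. Let $G$ be constant and symmetric, commute with $J$, and satisfy $\|G\|_{s+\rho\to s}\le C_s$ for all $s$. Then there is a unitary $O$ commuting with $J$, with $O^{\pm1}$ bounded on every $\mathcal H^s$, such that
$$O^{-1}(\Lambda+G)O=\operatorname{diag}(\lambda'_a),\qquad|\lambda_a'-\lambda_a|\le C\|G\|_{\rho/2\to-\rho/2}\,w_a^\rho.$$
All bounds are uniform in $G$, given the constants $C_s$.

*Proof.* Treat each sign separately. Let $e\in\{1,2\}$ be the order of $\Lambda$, and put $\vartheta=\|G\|_{\rho/2\to-\rho/2}$. By the Kato–Rellich theorem, $\Lambda+G$ is self-adjoint on $\mathcal H^e$, bounded below, and has compact resolvent.

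As forms, $\pm G\le C\vartheta(\Lambda+c)^{\rho/e}$ for every $c\ge1$. Choose $c$ so that both functions $x\pm C\vartheta(x+c)^{\rho/e}$ increase on $[0,\infty)$. Match the eigenvalues in increasing order. The min–max principle gives the eigenvalue bound, and hence $\langle\lambda'_a\rangle\asymp w_a^e$.

Since $\rho<e$, bootstrapping and interpolation show that the domain of $(\Lambda+G)^i$ is $\mathcal H^{ie}$, with equivalent norms. The map $O$ sending $e_a$ to the corresponding eigenvector is therefore an isomorphism of each $\mathcal H^{ie}$. Interpolation and duality give all $s$. ∎

## 3. An abstract reducibility theorem

Fix $\rho\in(0,1)$ and $\omega$ satisfying (1). Suppose that $\Phi$ is $\rho$-admissible and
$$H^\Phi=A+P(\varphi),\qquad A\text{ real, constant and diagonal},\qquad|A_{aa}-\sigma_a\lambda_a|\le Cw_a^\rho.$$
Suppose that for $N\ge N_*$ we have partitions $\mathcal P(N)$ of the index set into *blocks*, becoming coarser as $N$ increases. Let $\mathbb E_N$ take the block diagonal part; it is a contraction for $\|\cdot\|$. Assume, for some $\kappa\ge1$:

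* **(H1)** Each block has at most $N^\kappa$ elements, and $w$ varies by at most $N^\kappa$ on it.
* **(H2)** $\|\partial_\varphi^\alpha P\|\le C_\alpha\varepsilon'$ and $\|P-\mathbb E_NP\|\le C_s\varepsilon'N^{-s}$ for all $\alpha$ and all $s\ge0$.
* **(H3)** The compression of each component of $F_\Phi$ to each block is within $N^{1/2}$, in norm, of a scalar function of $\varphi$ with mean zero.

The *data* are $\gamma,\tau,\rho,\kappa,N_*$, the constants above, the admissibility bounds of $\Phi$, and the constant $c$ in (b) below. They do not include $\varepsilon'$. Define
$$B=\frac{(2\kappa+4)(\kappa+2)}\rho,\quad g=dB+1,\quad q=(g+1)s_0+1,\quad\beta=pq+(\tau+2)(g+1)+n.$$
Given a large $N_0$, put
$$N_{k+1}=N_k^{2\kappa+4},\qquad r_k=N_k^{-1/2},\qquad\eta_k=N_k^{-\beta},\qquad\mathcal P_k=\mathcal P(N_k).$$
Let the *low set* $\mathcal L_k$ be the union of the blocks of $\mathcal P_k$ meeting $\{w\le N_k^B\}$. These sets increase with $k$, and
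$$\mathcal L_k\subset\{w\le2N_k^B\},\qquad\#\mathcal L_k\le N_k^g,\qquad w^\rho\ge N_k^{\kappa+2}\ \text{ off }\mathcal L_{k-1}.\tag{7}$$

**Proposition 4.** Let $N_0$ be large in terms of the data, and let $\varepsilon'$ be small in terms of the data and $N_0$. Then the equation is $\rho$-reducible in each of the following cases.

**(a)** $J=1$, and $\omega\in\mathcal B(N_k^q)$ for only finitely many $k$.

**(b)** All of the following hold:

* $\omega\notin\mathcal B(N_k^q)$ for every $k\ge1$;
* $\sigma_aA_{aa}\ge cw_a$ for all $a$, with $c>0$;
* each block of $\mathcal P(N)$ containing both signs lies in $\{w\le N\}$;
* $|\omega\cdot l+A_{aa}-A_{bb}|\ge\eta_0/2$ for $a,b\in\mathcal L_0$ and $0<|l|\le N_0/2$.

*Proof.* In case (a), choose $k_0\ge1$ with $\omega\notin\mathcal B(N_k^q)$ for $k\ge k_0$, and redefine $\mathcal L_k=\emptyset$ for $k<k_0$. In case (b), put $k_0=0$. The last part of (7) will be used only for $k>k_0$.

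**Step 0: the induction.** Let $\|\cdot\|_{(r)}$ be the supremum of the operator norm on the strip $\sum_i|\operatorname{Im}\varphi_i|<r$. Let $P^{[k]}$ be the Fourier truncation of $\mathbb E_{N_k}P$ to $|l|\le N_k^{1/2}$. By (H2), for every $s$,
$$\|P-P^{[k]}\|\le C_s\varepsilon'N_k^{-s},\qquad\|P^{[k+1]}-P^{[k]}\|_{(r_{k+1})}\le C_s\varepsilon'N_{k+1}^{-s}.\tag{8}$$
For the second bound, note that the difference has degree at most $1/r_{k+1}$ and that $N_{k+1}$ is a fixed power of $N_k$.

For $k\ge1$ we construct analytic $U_k,P_k$ and constant $A_k$ with the following properties.

* **(I1)** $(A+P^{[k]})^{U_k}=A_k+P_k$. Both $U_k$ and $A_k$ are $\mathcal P_{k-1}$-block diagonal. For real $\varphi$, $U_k^\sharp=U_k^{-1}$. The operator $A_k$ is Hermitian and commutes with $J$.
* **(I2)** $\|U_k^{\pm1}\|_{(r_k)}\le\exp\big(\sum_{1\le i<k}2/N_i\big)\le2$ and $\|P_k\|_{(r_k)}\le\eta_k^3$.
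* **(I3)** On $\ell^2(\mathcal L_{k-1})$ we have $\|U_k^{-1}DU_k\|\le N_{k-1}^{3/4}$, and any two eigenvalues $\mu,\mu'$ of $A_k$ on this space satisfy
$$|\omega\cdot l+\mu-\mu'|\ge\eta_{k-1}/2\qquad(0<|l|\le N_{k-1}/2).$$

These hold for $k=1$ with $U_1=1$ and $A_1=A$. Assume them at step $k$, and write $N=N_k$, $\eta=\eta_k$. By (I1), $P_k$ is $\sharp$-symmetric and $\mathcal P_k$-block diagonal.

In each block of $\mathcal P_{k-1}$, choose an orthonormal joint eigenbasis $f_a$ of $A_k$ and $J$, indexed by that block. Write $A_kf_a=\mu_af_a$.

**Step 1: choosing phases.** A *group* is either $\mathcal L_k$ or a block of $\mathcal P_k$ outside $\mathcal L_k$. Each group has at most $N^g$ elements. A *resonance* is a triple $(a,b,l)$, with $a,b$ in the same group, such that
$$|l|\le N,\qquad|\omega\cdot l+\mu_a-\mu_b|<\eta.$$
Resonances define a graph on the indices. In each component choose a spanning tree, one resonance for each tree edge, and a root $o$. **Choose the root in $\mathcal L_{k-1}$ whenever possible.** Define $m_a\in\mathbb Z^n$ by $m_o=0$ and $m_a-m_b=l$ on tree edges. Then
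$$|m_a|\le N^{g+1},\qquad|\omega\cdot m_a+\mu_a-\mu_o|\le N^g\eta.$$
Outside $\mathcal L_k$, (H1) gives the better bound $|m_a|\le N^{\kappa+1}$.

For any resonance, $l'=l-m_a+m_b$ satisfies $|l'|\le3N^{g+1}$ and $|\omega\cdot l'|\le3N^g\eta$. By (1) and the choice of $\beta$, $l'=0$. Thus
$$l=m_a-m_b\quad\text{for every resonance}.\tag{9}$$

**Step 2: the phases vanish on the previous low set.** Let $a\in\mathcal L_k$ have root $o$. Use (3) and (4) with $\Psi=\Phi U_k$, $f=f_a$, $f'=f_o$ and $l=m_a$.

The vectors $U_kf_a$ and $U_kf_o$ are supported in $\mathcal L_k$. By (7), Cauchy's estimates and admissibility,
$$\|\partial_\varphi^\alpha(\Psi f_a)\|_{\mathcal H^s}\le C_{s,\alpha}N^{B(s+|\alpha|)}\qquad(s\ge0),$$
and likewise for $f_o$. Since $X=\pm e^{im_a\cdot\varphi}\langle\cdot,J\Psi f_o\rangle\Psi f_a$, we obtain
$$\|X\|_{\mathrm{HS},s_0}\le CN^{(g+1)s_0}\le N^q.$$
Also $H^\Psi=A_k+P_k+U_k^{-1}(P-P^{[k]})U_k$. So (3), (8) and (I2) give
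$$\|T_\omega X\|_{\mathrm{HS},0}\le CN^g\eta\le N^{-pq}.$$
Because $\omega\notin\mathcal B(N^q)$, (4) yields
$$|m_a+c_\Psi(f_a)-c_\Psi(f_o)|<1.$$

Each $f_b$ lies in a block of $\mathcal P_{k-1}$, which $U_k$ preserves. The scalar function in (H3) contributes nothing to $c_\Psi(f_b)$. Hence (2) gives
$$|c_\Psi(f_b)|\le4N_{k-1}^{1/2}+\sup_\varphi\|U_k^{-1}(DU_k)f_b\|.$$
This is at most $8N^{1/2}$ by Cauchy's estimate. For $b\in\mathcal L_{k-1}$ it is at most $5N_{k-1}^{3/4}$, by (I3).

It follows that $|m_a|\le17N^{1/2}$ on $\mathcal L_k$. If $a\in\mathcal L_{k-1}$, then also $o\in\mathcal L_{k-1}$, so $|m_a|\le11N_{k-1}^{3/4}\le N_{k-1}/2$. Since $N^g\eta<\eta_{k-1}/2$, (I3) forces $m_a=0$. In summary,
$$|m_a|\le N^{\kappa+1}\text{ everywhere},\qquad|m_a|\le17N^{1/2}\text{ on }\mathcal L_k,\qquad m_a=0\text{ on }\mathcal L_{k-1}.\tag{10}$$

**Step 3: conjugation.** On each block of $\mathcal P_k$, use norm (i) with $r=r_k/2$. Then
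$$|P_k|_*\le N^{\kappa+n}\|P_k\|_{(r_k)}\le\eta^2.$$
Lemma 2, applied blockwise in the basis $f_a$, gives $X_k$ and $P'$ with $|X_k|_*\le2\eta$ and $|P'|_*\le2\eta^2$ on every block. Let $P''$ be the part of $P'$ with $|l|>N$. Define
$$M_kf_a=m_af_a,\qquad R_k=e^{i\varphi\cdot M_k},\qquad Z_k=R_k^{-1}(P'-P'')R_k.$$
By (9), $Z_k$ is constant. Also $Z_k^\sharp=Z_k$ and $\|Z_k\|\le2\eta^2$. Set
$$U_{k+1}=U_ke^{X_k}R_k,\qquad A_{k+1}=A_k+\omega\cdot M_k+Z_k,$$
$$P_{k+1}=R_k^{-1}P''R_k+U_{k+1}^{-1}(P^{[k+1]}-P^{[k]})U_{k+1}.$$

For (I1), it remains to show that $Z_k$ commutes with $J$. Only case (b) needs an argument. By (7) and (10), $\pm J\,\omega\cdot M_i\le2nN_i^{-1}w$ as forms. Summing over the earlier steps gives $JA_k\ge cw/2$.

A block of $\mathcal P_k$ containing both signs lies in $\mathcal L_{k-1}$. By (9) and (10), every resonance in it has $l=0$. But eigenvalues belonging to opposite signs differ by at least $c>\eta$. So $Z_k$ does not couple opposite signs.

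For (I2), note that $\|R_k^{\pm1}\|_{(r_{k+1})}\le e^{1/N}$, because $r_{k+1}=N^{-\kappa-2}$. The same bound holds for $e^{\pm X_k}$. Together with (8), this gives
$$\|P_{k+1}\|_{(r_{k+1})}\le e^{-\sqrt N/4}+C_s\varepsilon'N_{k+1}^{-s}\qquad\text{for every }s.$$
This proves (I2). By the bounds in Lemma 2, it also shows that $\|P_k\|_{(r_k)}$, $\|X_k\|_{(r_k/2)}$ and $\|Z_k\|$ decay faster than every power of $N_k$.

For (I3), Cauchy's estimates and (10) give $\|U_{k+1}^{-1}DU_{k+1}\|\le CN^{1/2}\le N^{3/4}$ on $\mathcal L_k$. Now let $a,b\in\mathcal L_k$ and $|l|\le N/2$. If
$$|\omega\cdot(l+m_a-m_b)+\mu_a-\mu_b|<\eta,$$
then $(a,b,l+m_a-m_b)$ is a resonance by (10), so $l=0$ by (9). Adding $Z_k$ moves the eigenvalues of $A_k+\omega\cdot M_k$ by at most $\eta/4$. This proves (I3) and closes the induction.

**Step 4: convergence.** On a block, the $\mathcal H^s$ operator norm is at most $(\max w/\min w)^{|s|}$ times the $\mathcal H^0$ norm. By (H1), each $U_k$ is therefore admissible. Moreover $Z_k$ and all derivatives of $X_k$ decay faster than every power of $N_k$ on each $\mathcal H^s$.

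Let $k>k_0$. The rotation $R_k$ is the identity on $\mathcal L_{k-1}$. On every other block of $\mathcal P_{k-1}$ it is unitary, and there
$$\max w/\min w\le1+N_{k-1}^{-1},\qquad w^\rho\ge N_k^{\kappa+2}.$$
By (10), the factor $\Theta_k=e^{X_k}R_k$ thus satisfies
$$\|\Theta_k^{\pm1}\|_{s\to s}\le1+\frac{C_s}{N_{k-1}},\qquad\|\Theta_k^{\pm1}-1\|_{s+\rho\to s}\le\frac{C_s}{N_k},$$
$$\|\partial_\varphi^\alpha\Theta_k^{\pm1}\|_{s+\rho|\alpha|\to s}\le\frac{C_{s,\alpha}}{N_k}\qquad(\alpha\ne0).$$
Likewise $\|A_{k+1}-A_k\|_{s+\rho\to s}\le C_s/N_k$.

Leibniz's rule and induction on $|\alpha|$ show that $\partial_\varphi^\alpha U_k^{\pm1}$ is bounded from $\mathcal H^{s+\rho|\alpha|}$ to $\mathcal H^s$, uniformly in $k$. It converges in norm from $\mathcal H^{s+\rho(|\alpha|+1)}$ to $\mathcal H^s$. So the limit $U_\infty$ is $\rho$-admissible.

Passing to the limit in (I1) on $\mathcal H^\infty$ gives $H^{\Phi U_\infty}=A_\infty=J(\Lambda+G)$, with $G$ as in Lemma 3. Take $\mathcal U=\Phi U_\infty O$. ∎

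## 4. A lattice lemma

Let $k_1,\dots,k_r\in\mathsf L$ be independent, of length at most $N$, with span $E$. Their exterior product is a nonzero vector of a fixed lattice, so its length is bounded below. Hence their dual basis in $E$ has lengths at most $CN^{d-1}$. In particular, the orthogonal projection $\Pi_E$ satisfies
$$|\Pi_Eu|\le CN^{d-1}\max_i|u\cdot k_i|.\tag{$*$}$$

**Lemma 5.** Let $K\ge1$ and $t_0\ge N\ge1$. Let $\mathcal C\subset\mathsf L$ be a connected graph whose edges have length at most $N$. Suppose $y:\mathcal C\to\mathbb R^d$ is $1$-Lipschitz and satisfies
$$(y(j)-y(j'))\cdot(j-j')\ge K^{-1}|j-j'|^2\quad\text{for all }j,j'\in\mathcal C,$$
$$|y(j)\cdot(j-j')|\le Nt_0\quad\text{for adjacent }j,j'.$$
Then $\operatorname{diam}\mathcal C\le(C_1KN^d)^{d+1}t_0$, where $C_1$ depends only on $\mathsf L$.

*Proof.* Put $t_i=(C_1KN^d)^it_0$. Let $\mathcal C(j,t)$ be the component of $j$ in the subgraph induced on $\{|j'-j|\le t\}$, and let $E(j,t)$ be the span of its edge vectors. For $t\ge t_0$, each such vector $k$ satisfies $|y(j)\cdot k|\le2Nt$. By $(*)$,
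$$|\Pi_{E(j,t)}y(j)|\le CN^dt.$$

If $j'\in\mathcal C(j,t_{i+1}/2)$, then $E(j',t_i)\subset E(j,t_{i+1})$. We claim that for some $j$ and some $0\le i\le d$, equality holds for all such $j'$. Start with any $j$ and $i=d$. Whenever equality fails at $j'$, replace $(j,i)$ by $(j',i-1)$. Throughout, $\dim E(j,t_{i+1})\le i$, so the process stops by $i=0$.

For this pair $(j,i)$, each difference $j'-j$ lies in the common space. The monotonicity assumption gives
$$|j'-j|\le2CKN^dt_i\le t_{i+1}/4$$
if $C_1$ is large. Since also $N\le t_{i+1}/4$, no edge leaves $\mathcal C(j,t_{i+1}/2)$. This set is therefore all of $\mathcal C$. ∎

## 5. Proof of Theorem B

The entries of $V$ satisfy $|\hat V_{jj'}(l)|\le C_s\langle l,j-j'\rangle^{-s}$ for all $s$. For each $s$, choose $\vartheta=\vartheta_s>0$ so small that norm (ii) of $V$ is bounded by a constant independent of $s$ and $\omega$.

Apply Lemma 2 to $-\Delta+\varepsilon V$ with $\eta=1$. The smallness condition and the fixed point iteration are the same for all $s$. We obtain $\Phi=e^X$ with $H^\Phi=-\Delta+P$, where
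$$|\hat X_{jj'}(l)|+|\hat P_{jj'}(l)|\le C_s|\varepsilon|\langle l,j-j'\rangle^{-s}\quad\text{for all }s,$$
and $P$ is supported on $\big||j|^2-|j'|^2\big|\le1+2n|l|$. Thus $\Phi$ is admissible and $F_\Phi$ is bounded, uniformly in $\omega$ and small $\varepsilon$. This gives (H3).

Join $j,j'$ when $|j-j'|\le N$ and $\big||j|^2-|j'|^2\big|\le N$. Let $\mathcal P(N)$ consist of the connected components. On an edge, $|j\cdot(j-j')|\le N^2$. Lemma 5, with $y(j)=j$, $K=1$ and $t_0=N$, gives (H1).

A nonzero entry of $P-\mathbb E_NP$ has $|j-j'|>N$ or $1+2n|l|>N$. This gives (H2) with $\varepsilon'=|\varepsilon|$.

The data are uniform in $\omega$, so we can fix $N_0$ and then $\varepsilon_0$. For each $\varepsilon$, Lemma 1 and the Borel–Cantelli lemma show that almost every $\omega$ lies in only finitely many sets $\mathcal B(N_k^q)$. Apply Proposition 4(a). ∎

## 6. Proof of Theorem A

Choose $0<\nu\le1/3$ so that $V$ has order $t_*=1-3\nu$. Put $\lambda(\xi)=\sqrt{|\xi|^2+\mathsf m}$ and
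$$\rho=1-\frac\nu4,\qquad\tau=d(n+d)+2,\qquad\delta=\frac{\nu}{4(\tau+d+1)(d+1)}.$$

### 6.1 Geometry of wave resonances

Given independent $k_1,\dots,k_r\in\mathsf L$ and any $l_1,\dots,l_r\in\mathbb Z^n$, let $v\in\operatorname{span}(k_i)$ solve $v\cdot k_i=-\omega\cdot l_i$. For $0<\gamma\le1/2$, let $\mathcal D_\gamma$ consist of the $\omega\in\Omega$ satisfying (1) and
$$\big||v|-1\big|\ge\gamma N^{-\tau}\tag{11}$$
for every integer $N\ge1$ and all such choices with $|k_i|,|l_i|\le N$.

The vector $v$ is linear in $\omega$. In polar coordinates, each choice therefore excludes measure at most $C\gamma N^{-\tau}$. There are at most $CN^{d(n+d)}$ choices for each $N$. Hence $|\Omega\setminus\mathcal D_\gamma|\le C\gamma$.

Write $k=j-j'$ and $\xi=(j+j')/2$. Call $(j,j',l)$ a *link* if
$$|\xi|\ge R_0,\qquad|l|+|k|\le\langle\xi\rangle^\delta,\qquad|\omega\cdot l+\lambda(j)-\lambda(j')|\le\langle\xi\rangle^{-\nu}.$$

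**Lemma 6.** Let $\omega\in\mathcal D_\gamma$, and let $R_0$ be large in terms of $\gamma$. There is $m:\mathsf L\to\mathbb Z^n$ such that $l=m(j)-m(j')$ for every link, $|m(j)|\le\langle j\rangle^{1-\nu/2}$, and $m(j)=0$ for $|j|<R_0/2$.

*Proof.* Constants may depend on $\gamma$. Set $m=0$ at points belonging to no link, which include all $|j|<R_0/2$. In each remaining component of the link graph choose a point $j_0$. Put $R=|j_0|$ and $N=\lceil(2R)^\delta\rceil$, and let $\mathcal N$ be the ball of radius $R^{1-\nu/2}$ about $j_0$. Any link with an endpoint in $\mathcal N$ has $|l|+|k|\le N$.

Let $\mathcal C$ be the component of $j_0$ in the graph restricted to $\mathcal N$. On $\mathcal N$ we have $R/2\le\lambda\le2R$ and
$$\nabla^2\lambda=\lambda^{-1}(1-\nabla\lambda\otimes\nabla\lambda),\qquad|\nabla\lambda|<1.\tag{12}$$
Thus every link in $\mathcal C$ satisfies
$$|\omega\cdot l+\nabla\lambda(x)\cdot k|\le CNR^{-\nu/2}\qquad\text{for all }x\in\mathcal N.\tag{13}$$

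*The label $l$ is a linear function of $k$.* Choose links in $\mathcal C$, with labels $(l_i,k_i)$, such that the $k_i$ form a basis of the span $E$ of all its edge vectors. For any link $(l,k)$ in $\mathcal C$, Cramer's rule gives integers $z_0\ne0$ and $z_i$, of size at most $CN^d$, with $z_0k=\sum z_ik_i$. By (13), $l'=z_0l-\sum z_il_i$ satisfies
$$|l'|\le CN^{d+1},\qquad|\omega\cdot l'|\le CN^{d+1}R^{-\nu/2}.$$
By (1) and the choice of $\delta$, $l'=0$. So $l=Sk$, where the linear map $S:E\to\mathbb R^n$ is defined by $Sk_i=l_i$. The dual basis bound gives $\|S\|\le CN^d$.

*The function $\lambda$ is strongly convex along $E$.* Let $v$ be associated with the $(l_i,k_i)$, with $v=0$ if $E=0$. By (13) and $(*)$,
$$|\Pi_E\nabla\lambda-v|\le CN^dR^{-\nu/2}\le\tfrac12\gamma N^{-\tau}\quad\text{on }\mathcal N.$$
Since $|\nabla\lambda|<1$, (11) forces $|v|\le1-\gamma N^{-\tau}$. Therefore $|\Pi_E\nabla\lambda|\le1-\frac12\gamma N^{-\tau}$ on $\mathcal N$.

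*Confinement.* Differences of points of $\mathcal C$ lie in $E$. By (12), the map $y=\frac R2(\nabla\lambda-v)$ is $1$-Lipschitz and satisfies the monotonicity assumption of Lemma 5 with $K=8N^\tau/\gamma$. On a link, $v\cdot k=-\omega\cdot l$, so
$$|y(j)\cdot k|\le C(R^{1-\nu}+N^2)\le NR^{1-\nu}.$$
Lemma 5 with $t_0=R^{1-\nu}$ gives
$$N^d\operatorname{diam}\mathcal C\le CR^{1-3\nu/4}.$$
Hence no link from $\mathcal C$ leaves $\mathcal N$, and $\mathcal C$ is the whole component.

Set $m(j)=S(j-j_0)$ on $\mathcal C$. This is an integer vector, being a sum of labels along a path. It satisfies $|m(j)|\le CR^{1-3\nu/4}\le\langle j\rangle^{1-\nu/2}$. ∎

### 6.2 Normal form

Fix $\gamma$. All bounds below are uniform for $\omega\in\mathcal D_\gamma$ and small $\varepsilon\ne0$. Call $P$ *smoothing of size $\varepsilon'$* if $\|\partial_\varphi^\alpha P\|_{-s\to s}\le C_{\alpha,s}\varepsilon'$ for all $\alpha,s$. Conjugation by uniformly admissible families preserves this property.

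Let $\Sigma^t$ consist of the operators with entries $\hat Y_{jj'}(l)=y(l,k,\xi)$, where
$$|\partial_\xi^\alpha y(l,k,\xi)|\le C_{\alpha,s}\langle l,k\rangle^{-s}\langle\xi\rangle^{t-(1-\nu)|\alpha|}\quad\text{for all }\alpha,s\text{ and }\xi\in\mathbb R^d.$$
For (KG), $y$ is a $2\times2$ matrix. Then $V\in\Sigma^{t_*}$. The symbol of a product is
$$\sum_{l_1+l_2=l,\ k_1+k_2=k}y_1(l_1,k_1,\xi+k_2/2)\,y_2(l_2,k_2,\xi-k_1/2).$$
Peetre's inequality, the mean value theorem and Young's inequality give the usual rules:

* $\Sigma^t\Sigma^{t'}\subset\Sigma^{t+t'}$. For operators commuting with $J$, the commutator lies in $\Sigma^{t+t'-1+\nu}$.
* Elements of $\Sigma^t$ and their $\varphi$-derivatives map $\mathcal H^{s+t}$ boundedly to $\mathcal H^s$. This uses only the estimates with $\alpha=0$.
* A *multiplier of order $t'$* maps $\Sigma^t$ to $\Sigma^{t+t'}$. By this we mean entr(y)wise multiplication by a function satisfying the estimates of order $t'$, with polynomial growth in $(l,k)$ in place of decay.

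We also use Borel's summation lemma: a series of symbols whose orders decrease to $-\infty$ has an asymptotic sum, with uniform bounds for uniformly bounded families.

Take an even smooth cutoff $\chi$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. For a large constant $C_2$, put
$$\zeta=\chi\Big(\frac{1+|l|+|k|}{\langle\xi\rangle^\delta}\Big)\big(1-\chi(|\xi|/C_2)\big).$$
This is a multiplier of order $0$. The multiplier $1-\zeta$ has every negative order, since $\langle\xi\rangle\le C\langle l,k\rangle^{1/\delta}$ on its support.

We apply §2.2 twice, with $A=J\Lambda$ and the following cutoffs. For (HW), only the second is needed.

1. Take $\pi=\zeta$ on entries of opposite signs and $\pi=0$ on the others. On its support,
$$|\Xi|=|\omega\cdot l\pm(\lambda(\xi+k/2)+\lambda(\xi-k/2))|\ge\langle\xi\rangle.$$
So $\mathcal S$ has order $-1$.
2. Work with operators commuting with $J$, and take $\pi=1-\chi(\langle\xi\rangle^\nu\Xi)$. Here
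$$\Xi=\omega\cdot l\pm\int_{-1/2}^{1/2}\nabla\lambda(\xi+tk)\cdot k\,dt,\qquad|\partial_\xi^\alpha\Xi|\le C_\alpha\langle l,k\rangle^{C_\alpha}\langle\xi\rangle^{-|\alpha|}.$$
The function $(1-\chi(x))/x$ is bounded with all its derivatives. By the chain rule, $\pi$ has order $0$ and $\mathcal S$ has order $\nu$.

In both cases,
$$[\mathcal S\Sigma^t,\Sigma^{t'}]\subset\Sigma^{t+t'-t_*-\nu}.\tag{14}$$

**Lemma 7.** In either case, let $P=P^\sharp$ be $O(\varepsilon)$ in $\Sigma^{t_*}$. There is $Y=Y^\sharp$, also $O(\varepsilon)$ in $\Sigma^{t_*}$, such that for $X=-\mathcal SY$:

* $e^X$ is uniformly $\rho$-admissible, and $\|De^X\|_{\rho\to0}=O(\varepsilon)$;
* $(J\Lambda+P)^{e^X}-J\Lambda-(1-\pi)Y$ is smoothing of size $|\varepsilon|$.

*Proof.* Let $\mathcal R_i$ be the sum of the first $i$ terms of (6). By (14), the $i$-th term has order $t_*-i\nu$. Changing $Y$ by an element of $\Sigma^t$, with $t\le t_*$, changes that term by an element of $\Sigma^{t-i\nu}$.

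Define $Y_0=P$ and $Y_{i+1}=P+\mathcal R_{i+1}(Y_i)$. By induction, $Y_{i+1}-Y_i=O(\varepsilon)$ in $\Sigma^{t_*-(i+1)\nu}$. Take an asymptotic sum and symmetrize it. This gives $Y=Y^\sharp$ with
$$Y-P-\mathcal R_i(Y)=O(\varepsilon)\quad\text{in }\Sigma^{t_*-(i+1)\nu},\ \text{for every }i.$$

In the first case, $X$ has negative order and is bounded on each $\mathcal H^s$. In the second, $X$ is skew-symmetric of order $1-2\nu$, and $[\Lambda^s,X]\Lambda^{-s}$ is bounded for every $s$. Galerkin approximation and the energy estimate then give a unitary group $e^{tX}$ with $\|e^{tX}\|_{s\to s}\le e^{C_s|t|}$.

In both cases, iterate Duhamel's formula
$$\partial_\varphi e^{tX}=\int_0^te^{t'X}(\partial_\varphi X)e^{(t-t')X}dt'.$$
Since $1-2\nu\le\rho$, this proves the first assertion, for all $e^{tX}$ with $|t|\le1$.

Finally, expand the integral expression in (5) to order $i$. The Taylor remainder is an integral of conjugates by $e^{tX}$ of operators that are $O(\varepsilon)$ in $\Sigma^{t_*-(i+1)\nu}$. Since $i$ is arbitrary, the second assertion follows. ∎

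The first application removes the entries of opposite signs, up to a smoothing operator. Apply the second to the remaining part that commutes with $J$. Multiply the resulting $(1-\pi)Y$ by $\zeta$, at the cost of another smoothing term.

Take $R_0=\log(1/|\varepsilon|)$ and move the entries with $|\xi|<R_0$ into the remainder. Each of their smoothing seminorms is $O(|\varepsilon|R_0^C)=O(|\varepsilon|^{1/2})$. We have obtained a uniformly admissible $\Phi_1$ with
$$H^{\Phi_1}=J\Lambda+Z(\varphi)+P_1(\varphi),\qquad\|F_{\Phi_1}\|_{\rho\to0}=O(\varepsilon).$$
Here $P_1$ is smoothing of size $|\varepsilon|^{1/2}$. The operator $Z$ is symmetric, commutes with $J$, and satisfies $\|Z\|_{s+\rho\to s}=O(\varepsilon)$. Its entry $(j,j',l)$ in the sign $\sigma$ vanishes unless $(j,j',\sigma l)$ is a link.

### 6.3 Application of Proposition 4

With $m$ from Lemma 6, put $\Phi_2=\operatorname{diag}(e^{i\sigma_am(j)\cdot\varphi})$. This family is uniformly admissible, and $|m(j)|\le CR_0^{-\nu/4}\langle j\rangle^\rho$. By Lemma 6, $\Phi_2^{-1}Z\Phi_2$ is constant, so it equals $Z(0)$. Hence
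$$(J\Lambda+Z)^{\Phi_2}=J(\Lambda+G),\qquad G=\operatorname{diag}(\omega\cdot m(j))+JZ(0).$$
For every $s$, $\|G\|_{s+\rho\to s}=o(1)$ as $\varepsilon\to0$. Take $O$ from Lemma 3 and put $\Phi_3=\Phi_1\Phi_2O$. By (2), $\|F_{\Phi_3}\|_{\rho\to0}=o(1)$.

The vectors $c_{\Phi_3}(e_a)$ are real and have size $o(1)w_a^\rho$. Round their coordinates toward zero to obtain $m'_a\in\mathbb Z^n$, and put
$$\Phi=\Phi_3\operatorname{diag}(e^{-im'_a\cdot\varphi}).$$
Then $\Phi$ is uniformly $\rho$-admissible and $H^\Phi=A+P$. Here $P$ is smoothing of size $|\varepsilon|^{1/2}$, and $A$ is real, constant and diagonal. Moreover,
$$|A_{aa}-\sigma_a\lambda_a|\le o(1)w_a^\rho,\qquad\|F_\Phi\|_{\rho\to0}\le C,\qquad|c_\Phi(e_a)|\le1.\tag{15}$$

Let $\mathcal P(N)$ consist of the block $\{w\le N^{1/4}\}$ and singletons. We check the hypotheses for large $N$.

* (H1) holds with $\kappa=d$.
* (H2) holds with $\varepsilon'=|\varepsilon|^{1/2}$, because $P$ is smoothing.
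* (H3) holds on the large block, where the compression of $F_\Phi$ has norm at most $CN^{1/4}$. On a singleton, the compression is a scalar function whose mean has size at most $1$.

By (15), $\sigma_aA_{aa}\ge cw_a$ for small $\varepsilon$. Only the large block can contain both signs.

Fix $N_0\ge1/\gamma$ large enough for Proposition 4. Remove from $\mathcal D_\gamma$ the sets $\mathcal B(N_k^q)$ for $k\ge1$. Also remove those $\omega$ for which
$$|\omega\cdot l+\sigma_a\lambda_a-\sigma_b\lambda_b|<\eta_0\quad\text{for some }a,b\in\mathcal L_0,\ 0<|l|\le N_0.$$
By Lemma 1, the complement in $\Omega$ of the remaining set has measure at most
$$C\gamma+C\sum_{k\ge1}N_k^{-q}+CN_0^{n+2g}\eta_0\le C'\gamma,$$
with $C'$ independent of $\gamma$ and $\varepsilon$.

For small $\varepsilon$, (15) gives the last condition of Proposition 4(b) on the remaining set. The equation is therefore $\rho$-reducible there. Since $\gamma$ was arbitrary, the reducibility assertion of Theorem A follows.

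### 6.4 Reality

We first show that the final eigenvalues satisfy
$$\omega\cdot l+\mu_a-\mu_b\ne0\qquad\text{whenever }\sigma_a\ne\sigma_b.\tag{16}$$
For $l=0$, this follows from $JA_\infty\ge c/2$.

For $l\ne0$, let $f$ be a unit eigenvector of $A_\infty$ with eigenvalue $\mu$, and let $\Pi_k$ project onto $\mathcal L_{k-1}$. By (10),
$$(A_k-\mu)\Pi_kf=-\Pi_k\sum_{i\ge k}Z_if.$$
The right side has norm at most $\eta_k$, while $\|\Pi_kf\|\to1$. So for large $k$, $\mu$ is within $2\eta_k$ of the spectrum of $A_k$ on $\mathcal L_{k-1}$. Now (I3) gives (16).

Suppose $W$ is real, and put $\mathsf C(z_+,z_-)=(\overline{z_-},\overline{z_+})$. Then $\mathsf CH\mathsf C=-H$. Thus $\widetilde{\mathcal U}=\mathsf C\,\mathcal U\,\mathsf C$ is admissible and reduces $H$ to the diagonal operator with entries $\tilde\mu_{(j,\sigma)}=-\mu_{(-j,-\sigma)}$.

The family $S=\mathcal U^{-1}\widetilde{\mathcal U}$ satisfies
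$$(\omega\cdot l+\mu_a-\tilde\mu_b)\hat S_{ab}(l)=0.$$
By (16), each column $Se_b$ is supported on a single sign. That sign is $\sigma_b$, because $\langle JSe_b,Se_b\rangle=\sigma_b$. Hence $S$ commutes with $J$.

With $\Pi_\pm=(1\pm J)/2$, the family
$$\mathcal U\Pi_++\widetilde{\mathcal U}\Pi_-=\mathcal U(\Pi_++S\Pi_-)$$
is admissible, reduces $H$ to a constant real diagonal operator with the stated asymptotics, and commutes with $\mathsf C$. This completes the proof of Theorem A. ∎

**Source paper.** [BLM] D. Bambusi, B. Langella, R. Montalto, *Reducibility of non-resonant transport equation on $\mathbb T^d$ with unbounded perturbations*, arXiv, 2018. The works named in §1 are cited for context and credit; none of their theorems is used in the proofs.
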